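\documentclass[11pt,letterpaper]{amsart}
\usepackage{times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\bt}{{\mathbb T}}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\cl}{\mathcal L}
\newcommand{\ca}{\mathcal A}
\newcommand{\les}{\lesssim}
\newcommand{\lan}[1]{\langle #1\rangle}

\begin{document}

\title[Well-posedness characterizes KdV]{Well-posedness Below $H^{-\frac45}(\mathbb T)$ Characterizes the Periodic Korteweg--de Vries Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Hamiltonian equations on the circle which have the linear part and the symmetries of KdV, and a general quadratic nonlinearity with smooth symbol. We prove that each of them is locally well-posed in $H^s(\bt)$ for $s>-\frac45$, for data of any size, and that each of them other than KdV is ill-posed for $s<-\frac45$. Thus $-\frac45$ is the exact limit of the well-posedness theory which does not use the special structure of KdV. The best previous result in this direction, due to McConnell and Oh, is for small data and $s>-\frac23$.
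\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real, mean-zero solutions of
\begin{equation}\label{eq:main}
\left|\begin{array}{l}u_t+u_{xxx}=\p_xB(u,u)\\ u|_{t=0}=u_0\in H^s(\bt),\end{array}\right.
\qquad B(u,u)_n=\sum_{n_1+n_2=n}m(n_1,n_2,-n)\,u_{n_1}u_{n_2}.
\end{equation}
Throughout, $m$ is a smooth, real, symmetric function on $\{\xi_1+\xi_2+\xi_3=0\}\setminus\{0\}$ such that
\[
m(\lambda\xi)=m(\xi)\quad\text{for }\lambda\ne0,\qquad m(1,-1,0)=1.
\]
These conditions say that \eqref{eq:main} is Hamiltonian and has the reflection, scaling and Galilean symmetries of the Korteweg--de Vries (KdV) equation. KdV itself is the case $m\equiv1$. Another example is $m=1+c\,(\xi_1\xi_2\xi_3)^2|\xi|^{-6}$.

For KdV, Bourgain \cite{Bo} proved well-posedness in $L^2$. Kenig, Ponce and Vega \cite{KPV} reached $s>-\frac12$, and Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} reached $s=-\frac12$. The bilinear estimates in these works see only absolute values of Fourier coefficients, so they apply to every $m$. Since \eqref{eq:main} conserves the $L^2$ norm, smooth data therefore have global smooth solutions. Below $-\frac12$ the KdV flow is not uniformly continuous \cite{CCT}. Nevertheless, Kappeler and Topalov \cite{KT} used complete integrability to extend it continuously to $H^s$ for all $s\ge-1$; see also Killip and Vi\c san \cite{KV}. Molinet \cite{Mo} showed that this range is optimal.

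It is natural to ask how much of the range $-1\le s<-\frac12$ really depends on integrability. Building on the work of Takaoka, Tsutsumi and Nakanishi on modified KdV \cite{TT,NTT}, McConnell and Oh \cite{MO} proved without integrability that KdV is locally well-posed for small data when $s>-\frac23$. On the line, Chapouto, Correia and Ramos \cite{CCR} recently reached the scale of $H^{-1}$ in certain Fourier--Lebesgue spaces, also without integrability. One might therefore hope that better normal forms would recover the whole periodic range. We show that they can reach $-\frac45$ and cannot go further.

\begin{theorem}\label{th:1}
Let $-\frac45<s\le-\frac12$. For each $\varrho>0$ there is $T>0$ such that the data-to-solution map of \eqref{eq:main} extends continuously from smooth data to all real, mean-zero $u_0$ with $\|u_0\|_{H^s}<\varrho$, with values in $C([0,T];H^s(\bt))$.
\end{theorem}

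\begin{theorem}\label{th:2}
Suppose that $m\not\equiv1$. Let $s<-\frac45$ and $\varrho,T>0$. Then there are $u_0$ with $\|u_0\|_{H^s}<\varrho$, two sequences $u^{+,k},u^{-,k}$ of smooth solutions of \eqref{eq:main}, a time $t\in(0,T]$ and a frequency $n$ such that
\[
u^{\pm,k}(0)\to u_0\ \text{ in }H^s,\qquad \liminf_{k\to\infty}|u_n^{+,k}(t)-u_n^{-,k}(t)|>0.
\]
\end{theorem}

So the flow has no continuous extension, even with values in distributions. Combined with \cite{KT}, this gives a characterization: \emph{equation \eqref{eq:main} is well-posed for some $s<-\frac45$ if and only if it is KdV.} For $m\not\equiv1$ we know of no earlier well-posedness result below $-\frac12$. We leave open the endpoint $s=-\frac45$ and the global existence of the solutions in Theorem~\ref{th:1}.

The exponent arises as follows. In $H^{-\si}$ a mode of frequency $N$ can have amplitude $N^\si$. Four-wave resonances shift its time frequency by $N^{2\si-1}$, and five-wave resonances change its amplitude at the relative rate $N^{3\si-3}$. Together, these effects make the phase of a resonant quintuple a pendulum, $\ddot\Theta\approx N^{5\si-4}\sin\Theta$. For $\si<\frac45$ the feedback is weak at high frequency. For $\si>\frac45$ we build a chain of inverted pendulums, each faster than the one before. A disturbance of the last one topples the whole chain, in a time independent of its length. This is the mechanism proposed by Lorenz \cite{Lo} for the loss of predictability in fluids. It requires a nonzero five-wave amplitude, a quantity used as a test of integrability in \cite{ZOOC}. We show that such a chain exists for every $m\not\equiv1$.

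To justify this picture we use a continuous normal form, in the spirit of \cite{GW,We,Tr}, which removes interactions in decreasing order of their resonance function. In this order the low-frequency singularities cancel, so it plays the role of the modulation restriction in \cite{MO}. What remains are interactions between nearly equal frequencies. For every $m$ these are modeled by the cubic Schr\"odinger equation (NLS), and we treat them with finitely many polynomial identities taken from its Lax pair \cite{ZS}. No integrability of \eqref{eq:main} is used.

Section~\ref{s:not} fixes notation and Section~\ref{s:lin} contains two general estimates. In Section~\ref{s:set} we construct the normal form, and in Section~\ref{s:est} we estimate the resulting equation. Theorems~\ref{th:1} and~\ref{th:2} are proved in Sections~\ref{s:th1} and~\ref{s:th2}.

\section{Notations}\label{s:not}

We write $u=\sum u_ne^{inx}$ and $\cl=\p_t+\p_x^3$, so that $\cl u_n=(\p_t-in^3)u_n$. For dyadic $N$, $P_N$ projects onto $N\le|n|<2N$, and $\ell^p_N$ is the $\ell^p$ norm over $N\le n<2N$. Space-time norms are taken over $[0,T]\times\bt$ with $T\le1$. A bound by $N^{c+}$ means a bound by $C_\epsilon N^{c+\epsilon}$ for every $\epsilon>0$. We always assume
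\[
|\si-\tfrac45|\le10^{-4}.
\]
Exponents written as decimals are rounded with room to spare, and may be checked at $\si=\frac45$.

Let $\Gamma_k=\{n\in\mathbb R^k:\sum n_j=0\}$. On $\Gamma_k$, let $N_1\ge\dots\ge N_k$ be the numbers $|n_j|$ in order, let $n_I=\sum_{j\in I}n_j$, and let $\Om=\sum n_j^3$. Then
\begin{equation}\label{eq:Om}
\Om=3n_1n_2n_3\ \text{ on }\Gamma_3,\qquad \Om=3n_{12}n_{13}n_{14}\ \text{ on }\Gamma_4.
\end{equation}
On $\Gamma_4$ one of the three factors has size $\sim N_1$. If $N_4\le0.99N_1$, two of them do. If $N_4\ll N_3$, then $|\Om|\sim N_1^2N_3$. We abbreviate $m(a,b)=m(a,b,-a-b)$. For a pair $I=\{i,j\}$ we put $m_I=m(n_i,n_j)$ and $\Om_I=-3n_in_jn_I$.

We identify a symmetric symbol $G$ on $\Gamma_k$ with the Hamiltonian $\frac1{k!}\sum G(n)u_{n_1}\cdots u_{n_k}$, summed over nonzero integers. Its vector field is $X_G(u)_n=in\,\p G/\p u_{-n}$. If $F$ has degree $l$, the bracket $\{G,F\}=dG[X_F]$ has symbol
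\begin{equation}\label{eq:br}
i\sum_{|I|=l-1}n_I\,F\big((n_j)_{j\in I},-n_I\big)\,G\big(n_I,(n_j)_{j\notin I}\big).
\end{equation}
The Hamiltonian of \eqref{eq:main} is $H_2+2m$, where $H_2=n_1^2$. Note that $\{H_2,F\}=-i\Om F$.

Finally, put $m_*=m(1,1)^2$ and
\[
f(x)=m(1,-x),\qquad V(y)=m(1,e^y)^2-m(1,-e^y)^2.
\]
The symmetries of $m$ give $f(0)=1$ and $f(-x)=f(\frac x{1+x})$, whence $f'(0)=0$. Thus $V$ is even, $V(0)=m_*-1$, and
\begin{equation}\label{eq:V}
V(\log x)=f(\tfrac x{1+x})^2-f(x)^2,\qquad |V^{(j)}(y)|\les e^{-3|y|}.
\end{equation}

\section{Linear and multilinear estimates}\label{s:lin}

\begin{lemma}\label{le:str}
If $J$ is an interval with $|J|\le2/N$, then
\[
\|e^{-t\p_x^3}P_Nv\|_{L^6(J\times\bt)}\les N^{-\frac16+}\|v\|_{L^2}.
\]
Consequently, for functions of $(t,x)$,
\[
\|P_Nv\|_{L^6}\les N^{0+}\big(\|P_Nv\|_{L^\infty L^2}+N^{-1}\|\cl P_Nv\|_{L^1L^2}\big).
\]
\end{lemma}

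\begin{proof}
We use \cite[Theorem 2.2]{BD}: if $E$ is a $1/N$-separated subset of a compact smooth arc of positive curvature, then the $L^6$ average of $\sum_{\xi\in E}a_\xi e^{iX\cdot\xi}$ over a disc of radius $\gtrsim N^2$ is $\les N^{0+}\|a\|_{\ell^2}$. The first claim is the case $\xi=(n/N,n^3/N^3)$, $X=(Nx,N^3t)$. For the second, cut $[0,T]$ into $O(N)$ intervals of length at most $1/N$, each carrying at most a fraction $1/N$ of $\|\cl P_Nv\|_{L^1L^2}$. Apply Duhamel's formula on each and sum the sixth powers.
\end{proof}

Given $M_I\in\{0\}\cup2^{\mathbb Z}$ for each $I$, we call $\{n\in\Gamma_k:M_I/4\le|n_I|\le4M_I\ \forall I\}$ a \emph{cell}. Its \emph{core} is defined with $2$ in place of $4$. On a cell we measure derivatives with respect to the Euclidean norm $(\sum_{M_I\ne0}n_I^2/M_I^2)^{1/2}$. A symbol is \emph{regular} if there is $C$ such that its derivatives of each order $j\ge0$ are $O_j(N_1^C)$ on all cells with $N_1\gtrsim1$. By \eqref{eq:Om}, the symbols to which we apply the next lemma are all regular, uniformly in their parameters.

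\begin{lemma}\label{le:mult}
Let $G$ be regular, and suppose that $|G|\les a$ where $|n_j|\sim K_j$ for all $j$, with $a\gtrsim N_1^{-10}$. Then the first derivatives of $G$ are $O(aN_1^{0+})$ on the corresponding cores. Moreover, if $\sum1/p_j=1$, the multilinear form with symbol $G$ satisfies
\[
|G(P_{K_1}v_1,\dots,P_{K_k}v_k)|\les aN_1^{0+}\prod\|P_{K_j}v_j\|_{L^{p_j}(\bt)}.
\]
\end{lemma}

\begin{proof}
Multiply $G$ by a smooth cutoff to a cell. Interpolating between the supremum and a derivative of very high order, we find that each fixed derivative of the product is $O(aN_1^{0+})$. Hence the product is a superposition of characters $e^{iy\cdot n}$ of total mass $O(aN_1^{0+})$. On the lattice, each condition $n_I=0$ is also an average of characters. A character translates the functions $v_j$, so H\"older's inequality applies. Only $O(\log^C(2+N_1))$ cells are needed to cover the lattice points.
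\end{proof}

\section{Problem set-up}\label{s:set}

\subsection{The normal form}
Let $\chi$ be smooth, even, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Let $\kappa_0$ be smooth, even, symmetric and homogeneous of degree zero on $\Gamma_4$, with $\kappa_0=1$ if $N_4\ge0.99N_1$ and $\kappa_0=0$ if $N_4\le0.9N_1$. The normal form depends on a parameter $\tau\in[0,\tau_*]$, $\tau_*\le1$, and we write $L=1/\tau$. With $c_0>0$ small, define
\begin{gather*}
h_3=2m\chi(\tau\Om),\qquad F_3=2im\chi'(\tau\Om),\qquad g^\tau=\{h_3,F_3\},\qquad\gamma=\int_0^\tau g^{\tau'}d\tau',\\
\kappa=\kappa_0\,\big(1-\chi(c_0\tau|n|^2)\big),\qquad\zeta=\kappa+(1-\kappa)\chi(\tau\Om),\\
h_4=\zeta\gamma,\qquad F_4=i\Om^{-1}\big((\zeta-1)g^\tau+\gamma\,\p_\tau\zeta\big).
\end{gather*}
These are chosen so that
\begin{equation}\label{eq:hom}
\p_\tau h_3=\{H_2,F_3\},\qquad\p_\tau h_4=\{h_3,F_3\}+\{H_2,F_4\}.
\end{equation}
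Let $u$ be a smooth solution, and solve $\p_\tau w^\tau=-X_F(w^\tau)$, $w^0=u$, where $F=F_3+F_4$. Lemma~\ref{le:nf} below shows that this is possible. Put $R^\tau=\p_tw^\tau-X_{H_2+h_3+h_4}(w^\tau)$. Then $R^0=0$, and \eqref{eq:hom} gives
\begin{equation}\label{eq:R}
\p_\tau R^\tau=-dX_F(w^\tau)R^\tau+X_{E_5+E_6}(w^\tau),
\end{equation}
where $E_5=\{h_4,F_3\}+\{h_3,F_4\}$ and $E_6=\{h_4,F_4\}$. We write $w=w^{\tau_*}$, $R=R^{\tau_*}$ and $H_5=\int_0^{\tau_*}E_5\,d\tau$.

By \eqref{eq:br},
\begin{equation}\label{eq:g}
g^\tau=-4\sum_{|I|=2}n_Im_Im_{I^c}\chi'(\tau\Om_I)\chi(\tau\Om_{I^c})=g_{12}+g_{13}+g_{14},
\end{equation}
where $g_I=-4n_Im_Im_{I^c}\Xi(\tau\Om_I,\tau\Om_{I^c})$ and $\Xi(y,y')=\chi'(y)\chi(y')-\chi(y)\chi'(y')$. Note that $\Om_I+\Om_{I^c}=\Om$. At integer frequencies, \eqref{eq:Om} yields the following support properties.
\begin{itemize}
\item[(S1)] $F_3$, $g^\tau$ and $F_4$ vanish unless $N_1^2\les L\les N_1^3$. Also $F_4$ vanishes unless $|\Om|\ge L$.
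\item[(S2)] Where $\kappa_0=0$, both $h_4$ and $F_4$ vanish unless $|\Om|\les L$.
\item[(S3)] The cutoff $\kappa$ does not contribute to $E_5$.
\end{itemize}
For (S1), note that if $L\ll N_1^2$ then $\p_\tau\zeta=(1-\kappa_0)\Om\chi'(\tau\Om)$, while $\kappa_0\ne1$ forces $\Om=0$ or $|\Om|\gtrsim N_1^2$. For (S3), all four frequencies on the support of $\kappa$ are $\gtrsim(L/c_0)^{1/2}$, and such frequencies do not occur in $h_3$ or $F_3$. Accordingly, we define $E_5$ at real frequencies by setting $\kappa=0$.

\subsection{A cancellation structure}
Individual terms of $g^\tau$ and $E_5$ are too large when one frequency is small. The next lemma shows that these singular terms cancel.

\begin{lemma}\label{le:can}
At real frequencies with $N_1\gtrsim1$,
\[
|\tau g^\tau|\les N_1^{-2},\qquad|\tau E_5|\les N_1^{-2+}N_3^{-2}.
\]
In particular, $|\gamma|+|h_4|\les N_1^{-2+}$ and $|\tau F_4|\les N_1^{-2+}|\Om|^{-1}$.
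\end{lemma}

\begin{proof}
\emph{The quartic symbol.} Let $|n_1|=N_1$ and $r=LN_1^{-2}$. We must show $|g^\tau|\les r$, so we may assume $r\ll N_1$. If $g_{1j}\neq0$, then $|\Om|\les L$ and $\min(|n_j|,|n_{1j}|)\les r$. Terms with $|n_{1j}|\les r$ are acceptable. If instead some $|n_j|\les r$, then \eqref{eq:Om} shows that a second frequency is $O(r)$, say $|n_3|+|n_4|\les r$. In that case $g_{12}=O(r)$. In $g_{13}$ and $g_{14}$ the factors $m$ are $1+O(r/N_1)$, and
\[
\tau|\Om_{13}-\Om_{23}|+\tau|\Om_{14}-\Om_{24}|\les r/N_1.
\]
Since $\Xi$ is antisymmetric, $g_{13}+g_{14}=O(r)$. As $g^{\tau'}$ vanishes unless $\tau'\gtrsim N_1^{-3}$, integration in $\tau'$ costs a logarithm. This gives the bounds on $\gamma$, $h_4$ and $F_4$.

\emph{The quintic symbol.} $E_5$ is a sum of a bounded number of terms $\int_0^\tau\mathcal T\,d\tau'$ and $\tau\mathcal T|_{\tau'=\tau}$, where
\[
\mathcal T=\sum_{|I|=2}n_Im_I\,a_1(\tau\Om_I)\,a_2(\tau\Om-\tau\Om_I)\,g^{\tau'}\big(n_I,(n_j)_{j\notin I}\big),\qquad a_1,a_2\in C_c^\infty.
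\]
Here $\Om-\Om_I$ is the resonance function of the quadruple in $g^{\tau'}$. With $L'=1/\tau'\ge L$, it suffices to prove
\begin{equation}\label{eq:T}
|\mathcal T|\les LL'N_1^{-2+}N_3^{-2}.
\end{equation}

Consider first a term with $|n_I|\les LK^{-2}$, where $K=\max_{i\in I}|n_i|$. If $K\gtrsim N_3$, it obeys \eqref{eq:T} by the quartic bound. If $K\ll N_3$, then $N_1^2N_3\sim|\Om-\Om_I|\les L$. Hence $|n_I|\les LN_1^{-2}$, and \eqref{eq:T} holds again.

In any other nonzero term, one frequency in $I$ has size $K$ and the other is $O(r)$, where now $r=LK^{-2}\ll K$. We group these terms according to the small frequency, say $p=n_5$, and decompose the large one with a smooth, even, dyadic partition of unity $\varphi(\cdot/K)$. Up to terms already treated, $\mathcal T$ is then a sum of a bounded number of expressions
\[
\sum_{i=1}^4\beta(n_i)\,g^{\tau'}(\nu^i),\qquad\beta(\xi)=\varphi(\xi/K)\,(\xi+p)\,m(\xi,p)\,a\big({-3}\tau\xi p(\xi+p)\big).
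\]
Here $\nu^i$ is $(n_1,\dots,n_4)$ with $p$ added to the $i$th entry, and $a(y)=a_1(y)a_2(\tau\Om-y)$ does not depend on $i$. We have $|\beta^{(j)}|\les K^{1-j}$. The last two factors of $\beta$ are invariant under $\xi\mapsto-\xi-p$, so $\beta=\beta_0+O(r)$, where $\beta_0$ is the odd part of $\beta$. Write $\beta_i=\beta(n_i)$ for $1\le i\le4$. We may assume that the term $i=1$ is nonzero, so that $\nu=\nu^1$ has $|\nu_1|\sim K$ and $|\Om(\nu)|\les L$.

\textbf{Case 1:} $\min|\nu_i|\le10^{-2}\max|\nu_i|$. By \eqref{eq:Om} we may assume $|\nu_{12}|\les r$ and $|\nu_{13}|\sim|\nu_{14}|\sim N_1$. Then $\beta_3=\beta_4=0$, $K\gtrsim N_3$ and $|\beta_1+\beta_2|\les r$. Along the segment from $\nu^1$ to $\nu^2$, only partial sums of size $\gtrsim K$ vary. So Lemma~\ref{le:mult} gives
\[
|g^{\tau'}(\nu^1)-g^{\tau'}(\nu^2)|\les(r/K)\,L'N_1^{-2+}.
\]
The sum is $O(rL'N_1^{-2+})$, as required.

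\textbf{Case 2:} all $|\nu_i|\sim K\sim N_1$. Since $\beta_0$ is odd, $2\sum\beta_0(\nu_i)$ is its centered third difference at $0$ with steps $\nu_{12},\nu_{13},\nu_{14}$. Hence $|\sum_{i=1}^4\beta_i|\les r+K^{-2}|\Om(\nu)|\les r$. We treat the three terms of \eqref{eq:g} separately, and by symmetry consider $G_i=g_{12}(\nu^i)$. Put $r'=L'K^{-2}\ge r$. Unless all $G_i$ vanish, $|n_{12}|\les r'$, and so $|\beta_1+\beta_2|+|G_i|\les r'$. In this region $|\nabla g_{12}|\les1$, and the derivatives of $g_{12}$ at fixed $\nu_{12}$ are $O(r'/K)$. Thus $|G_1-G_3|\les r$ and $|G_1-G_2|+|G_3-G_4|\les rr'/K$. It follows that
\[
\sum_{i=1}^4\beta_iG_i=G_3\sum_{i=1}^4\beta_i+(\beta_1+\beta_2)(G_1-G_3)+\beta_2(G_2-G_1)+\beta_4(G_4-G_3)
\]
is $O(rr')$, which is \eqref{eq:T}.
\end{proof}

\subsection{The reduced equation}
Take $\tau=\tau_*$, let $N_0$ be large depending on $\tau_*$, and let $n\ge N_0/2$. The frequency $n$ does not occur in $h_3$. On quadruples containing it, $h_4=\gamma$ if $\Om=0$, and $h_4=\kappa_0\gamma$ otherwise. If $\Om=0$, integrating \eqref{eq:g} gives
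\begin{equation}\label{eq:gam}
\gamma=-\frac23\sum_{I=\{i,j\},\ n_I\ne0}\frac{m_Im_{I^c}}{n_in_j}.
\end{equation}
At $(-n,n+x,-n-x-y,n+y)$ with $0<|x|,|y|\ll n$, we have $|\Om/\Om_I|\les(|x|+|y|)/n$ for every $I$. So \eqref{eq:gam} holds there with an error $O(n^{-3}(|x|+|y|))$. Counting orderings, we obtain
\begin{equation}\label{eq:red}
\cl w_n=i\phi_nw_n+i\sum_{xy\ne0}\mu(n,x,y)\,w_{n+x}\overline{w_{n+x+y}}\,w_{n+y}+R_n,
\end{equation}
where $\phi_n=\psi_n-\mu_n|w_n|^2$ and
\begin{equation}\label{eq:psi}
\psi_n=-\frac43\sum_{k>0}V\Big(\log\frac nk\Big)\frac{|w_k|^2}k,\qquad\mu_n=\frac{2(2-m_*)}{3n}.
\end{equation}
The coefficient $\mu$ is supported where $\kappa_0\ne0$, and $|\mu(n,x,y)-\mu_n|\les n^{-2+}(|x|+|y|)$.

\section{Estimates}\label{s:est}

\subsection{Normal form estimate}

\begin{lemma}\label{le:nf}
There is $c>0$ such that $\tau X_{F_3}$ and $\tau X_{F_4}$, as multilinear operators from $H^{-\si}$ to $H^{\frac23-\si}$, have norm $O(\tau^c)$. On bounded subsets of $H^{-\si}$ we also have $\|\tau X_F(v)\|_{H^k}\les_k\tau^c\|v\|_{H^k}$ for $k\ge0$.
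\end{lemma}

\begin{proof}
Since $|\tau F_3|\les N_1^{-2}N_3^{-1}$, the form $\tau F_3$ has norm $O(N_1^{-2}N_3^{-1/2})$ on dyadic blocks of $L^2$. For $F_4$, restrict to $|\Om|\sim L''\gtrsim N_1^2$. One pair sum is then $O((L''/N_1)^{1/2})$. Fixing it and using Cauchy--Schwarz in each pair, and summing over $L''$, we get the norm $O(N_1^{-7/2+})$. Now multiply by $N^{5/3-\si}$ for the output frequency $N$, and by $K^\si$ for each input frequency $K$. The results are $O(N_1^{\si-5/6})$ and $O(N_1^{2\si-11/6+})$. These are negative powers of $N_1$, and $N_1\gtrsim\tau^{-1/3}$. The last claim follows because the largest input frequency is $\gtrsim N$.
\end{proof}

Fix a radius $\varrho$. If $\tau_*$ is small, the maps $u\mapsto w^\tau$ and their inverses are defined on the ball of radius $2\varrho$ in $H^{-\si}$ and preserve smoothness. They fix $0$, and they differ from the identity by maps into $H^{2/3-\si}$ with small Lipschitz constant. We fix such a $\tau_*$. From now on constants may depend on $\varrho$ and $\tau_*$, but not on $N_0$.

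\subsection{Estimate of the remainder}

\begin{proposition}\label{pr:1}
If $T\le T_0(\varrho)$ and $u$ is a smooth solution with $\|u\|_{L^\infty H^{-\si}}\le\varrho$, then
\begin{gather*}
\|P_Nw\|_{L^6}\les N^{\si+},\qquad\|\cl P_Nw\|_{L^{6/5}L^2}\les N^{3\si-1+},\\
\|P_NR\|_{L^{6/5}}\les N^{4\si-3+},\qquad\|P_N(R-X_{H_5}(w))\|_{L^{6/5}}\les N^{0.15}.
\end{gather*}
For two such solutions, the differences satisfy the same bounds multiplied by
$\delta=\|w-\tilde w\|_{L^\infty H^{-\si}}$.
\end{proposition}

\begin{proof}
Assume the first bound for the moment. By Lemma~\ref{le:nf} and Bernstein's inequality, $\|P_K(w^\tau-w)\|_{L^6}\les K^{\si-1/3}$, so it holds for every $w^\tau$. We use Lemmas~\ref{le:mult} and~\ref{le:can} with all inputs in $L^6$. By (S1), integration in $d\tau/\tau$ costs only a logarithm of the largest frequency.

\emph{Quintic term.} A dyadic block of $\tau P_NX_{E_5}(w^\tau)$ is bounded in $L^{3/2}$ by
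\begin{equation}\label{eq:five}
N^{1-\si}N_1^{2\si-2+}N_3^{\si-2}N_4^\si N_5^\si\le N^{1-\si}N_1^{2\si-2+}N_5^{3\si-2}.
\end{equation}
As $N_5\les N\les N_1$, the sum is $O(N^{4\si-3+})$. If one input is smaller by $K^{-\nu}$ at each frequency $K$, with $0\le\nu\le\frac13$, the sum is smaller by $N^{-\nu}$. In particular we may replace $w^\tau$ by $w$ with an error $O(N^{0.15})$.

\emph{Sextic term.} Each term of $E_6$ is a product of two quartic symbols, joined at a frequency of size $P$. Let $K\gtrsim N$ be the largest frequency in the factor containing the output. In the other factor, let $K'$ be the largest frequency and $P'$ the smallest of the three inputs. Put $M=\max(P,P')\les K'$. Then $\tau\les M^{-2}$: this follows from (S1) if $P'\les P$, and from (S2) and \eqref{eq:Om} otherwise. Placing the second factor in $L^2$, we bound the block of $\tau P_NX_{E_6}$ in $L^{6/5}$ by
\[
N\,K^{2\si-2+}(K')^{2\si-2+}\,\tau M^{1+\si}.
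\]
If $\tau\les N^{-2}$, this sums to $O(N^{5\si-4+})$. If $\tau\gg N^{-2}$, then all frequencies in $F_4$ are $\ll N$, so the output lies in $h_4$ and $M\ll N$. By (S2) this factor has $\Om=0$, so its two inputs have sizes $N$ and $P$. We may then replace $K^{2\si-2}$ by $N^{\si-2}M^\si$, and the sum is again $O(N^{5\si-4+})$.

\emph{Conclusion.} By Bernstein's inequality, $X_{E_5+E_6}(w^\tau)$ is bounded in $L^1_\tau L^{6/5}_tH^{-\si}$. By \eqref{eq:R} and Lemma~\ref{le:nf}, $R-\int X_{E_5+E_6}(w^\tau)d\tau$ is bounded in $L^{6/5}H^{2/3-\si}$. This proves both bounds on $R$. At $\tau=\tau_*$, apart from finitely many frequencies, $h_3$ vanishes and $h_4$ is supported where $\Om=0$ or $\kappa_0\ne0$. Hence $\|P_NX_{h_3+h_4}(w)\|_{L^2}\les N^{3\si-1+}$, and the bound on $\cl w$ follows.

To remove the assumption, let $Y=\sup_NN^{-\si-\epsilon}\|P_Nw\|_{L^6}$ for a small $\epsilon$. Use Lemma~\ref{le:str} for $N>N'$ and Bernstein's inequality for $N\le N'$. The estimates above give
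\[
Y\les1+T^{1/6}(N')^{1/3}+(N')^{-1/3}(1+Y)^5.
\]
Choose $N'$ large and then $T_0$ small. Continuity in $T$ gives $Y\les1$, and Lemma~\ref{le:str} then gives the first bound for every $\epsilon$. All of these estimates are multilinear, so the same argument applies to differences.
\end{proof}

\subsection{Estimate of the near-diagonal term}
We now remove the sum in \eqref{eq:red}. Fix $c_*\in(0,\frac1{50}]$; constants may depend on it.

\begin{proposition}\label{pr:2}
For $n\ge N_0$ there are polynomials $z_n(w)$ and real polynomials $A_n(w)$ with the following properties. In the setting of Proposition~\ref{pr:1}, put $\theta_n(t)=\int_0^t(\phi_n+A_n)$, and let $N\le n<2N$.
\begin{itemize}
\item[(a)] $\|z-w\|_{\ell^2_N}\les N^{0.41}$. At any time when $w_k=0$ for $0<|k-n|\le c_*n$, we have $|z_n-w_n|\les N^{-1/2}$.
\item[(b)] $\cl z_n=i\dot\theta_nz_n+R_n+e_n$, where $|\dot\theta_n|\les N^{0.71}$ and $\|e\|_{L^1\ell^2_N}\les N^{0.15}$.
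\item[(c)] There are quadratic forms $Z_n,Z_n'$ in the variables $|w_k|^2$, $|k-n|\le c_*n$, such that
\[
\Big|\int_0^t\Big(A_n-\frac{Z_n}{N^3}\Big)\Big|\les N^{-0.1},\qquad\Big\|\int_0^t\Big(|w_n|^2-|z_n|^2-\frac{Z_n'}{N^2}\Big)\Big\|_{\ell^1_N}\les N^{0.9}.
\]
They have bounded coefficients and no term $|w_n|^4$, and $|w_n|^2$ divides $Z_n'$.
\end{itemize}
Except for the second claim in (a), these bounds hold for differences with the factor $\delta$.
\end{proposition}

We need some terminology. Let $v$ be supported in $[N/2,4N]$. A \emph{form of degree $d$} is a family, indexed by $n\in[N,2N)$, of sums
\[
C_n(v)=\sum c_n(h)\,v_{n+h_1}\overline{v_{n+h_2}}\,v_{n+h_3}\cdots,\qquad h\in\mathbb Z^d,\quad\textstyle\sum\pm h_j=0.
\]
Here and below $\pm=(-1)^{j-1}$. Put $\Om=\sum\pm((n+h_j)^3-n^3)$, and let $\Om C$ be the form with coefficients $\Om c_n$. For odd $d$,
\begin{equation}\label{eq:ibp}
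i(\Om C)_n=(\p_t-in^3)C_n-dC_n[\cl v].
\end{equation}
For even $d$ the same holds without $in^3$. A form is \emph{bounded} if the multilinear operator with coefficients $|c_n|$ has norm $O(N^{0+})$ from $\ell^2$ into $\ell^2_N$ (for odd $d$) or $\ell_N^\infty$ (for even $d$).

Split $\{1,\dots,d\}$ into at least $d-l$ groups, in each of which the numbers of odd and even indices differ by at most one, and prescribe $\sum\pm h_j$ on each group. A form has \emph{type $l$} if $|c_n|$ is dominated, uniformly in $n$, by a combination of indicator functions of such sets with total weight $O(N^{0+})$.

\begin{lemma}\label{le:type}
A form of type $1$ is bounded. If $C$ has type $2$ and degree at least $4$, then $N^{-1/2}C$ is bounded. If $C$ has type $3$, then $\lan{\Om/N}^{-1}C$ is bounded.
\end{lemma}

\begin{proof}
For one indicator function, the sum factors over the groups. A group of size one or two is bounded by $\ell^2$ norms, and a group of size three costs $N^{1/2}$. In the first two claims, if $d$ is odd there is a group of size one, which we place in $\ell^2_N$.

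For the last claim (compare \cite{BGR}), take nonnegative inputs. Dominate $\lan{\Om/N}^{-1}$ by $\sum_{|j|\les N^2}\lan j^{-1}\hat\varphi(\Om/N-j)$, where $\hat\varphi\ge0$ and $\varphi$ is supported in $[-1,1]$. Up to a logarithm, the form is then at most the average over $|t|\le1/N$ of the modulus of the factored sum, evaluated on free solutions. Each factor is a Fourier coefficient of a product of free solutions. At most one group has size three or four, and we put its factors in $L^6_x$. If $d$ is odd, we place a group of size one or three in $\ell^2_N$ by Plancherel's theorem. Lemma~\ref{le:str} concludes the proof.
\end{proof}

The next lemma constructs a complex coordinate for one spectral gap of the NLS Lax operator. Similar coordinates are used for KdV in \cite{KP}. Let $D=-i\p_x$. When $\sum\pm h_j=0$ we write $h_j=\xi_{j-1}+\xi_j$ with $\xi_0=\xi_d=0$, and we let $\xi_{(1)}\ge\xi_{(2)}\ge\cdots$ be the numbers $|\xi_j|$ in order.

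\begin{lemma}\label{le:nls}
There are formal series $b=b_1+b_3+\cdots$ and $\alpha=\alpha_2+\alpha_4+\cdots$, with $\alpha$ real, such that for trigonometric polynomials $q$,
\[
db\big[i(D^2q+2|q|^2q)\big]=i\alpha b,\qquad b_1=q_0,\qquad\alpha_2=4\|q\|_{\ell^2}^2-2|q_0|^2.
\]
Each term has the shape $\sum c(h)q_{h_1}\overline{q_{h_2}}q_{h_3}\cdots$ with $\sum\pm h_j=0$. For $b_d$ we have $|c|\les\prod\lan{\xi_j}^{-1}$, and for $\alpha_d$ we have $|c|\les\lan{\xi_{(1)}}\lan{\xi_{(2)}}\prod\lan{\xi_j}^{-1}$. If $q$ is constant, then $b=b_1$ and $\alpha=\alpha_2$.
\end{lemma}

\begin{proof}
Regard $L^2(\bt;\mathbb C)$ as a real Hilbert space and let $Q\varphi=q\bar\varphi$. Then $Qi=-iQ$, and $DQ+QD$ is the operator attached in the same way to $Dq$. Hence the equation $\dot q=i(D^2q+2|q|^2q)$ reads
\[
\dot Q=[\mathcal P,D+Q],\qquad\mathcal P=i(2D^2+DQ-QD+Q^2)=-\mathcal P^*.
\]
Let $\Pi$ project onto the constants. For small $q$, let $\Pi_q$ be the spectral projection of $D+Q$ near $0$, and let $U=\Pi_q\Pi(\Pi\Pi_q\Pi)^{-1/2}$. The operator $U^*(D+Q)U$ is symmetric on $\mathbb C$, so it has the form $\varphi\mapsto a\varphi+b\bar\varphi$ with $a$ real. Its time derivative is its commutator with $U^*\mathcal PU-U^*\dot U$. The latter is skew, so it equals $i\alpha/2$ with $\alpha$ real. This gives $\dot b=i\alpha b$.

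By the resolvent expansion, the Taylor coefficients of $U$ are combinations of words $S_0QS_1Q\cdots Q\Pi$, where each $S_j$ is $\Pi$ or $D^{-k}(1-\Pi)$ with $k\ge1$. Since $Q$ links the frequencies $\xi,\xi'$ through $q_{\xi+\xi'}$, the claim about $b_d$ follows. In $U^*\mathcal PU$ at most one weight $\lan{\xi_j}^{-1}$ is lost. In $U^*\dot U$, the cubic part of $\dot q$ adds two variables without weights. The linear part gives a factor $\sum_{j>l}\pm h_j^2=O(\xi_l^2+\xi_{(1)}\xi_{(2)})$, where $\xi_l$ lies between $U^*$ and $U$ and so carries the weight $\lan{\xi_l}^{-2}$. This proves the claim about $\alpha_d$.

To find $\alpha_2$, compare the coefficients of $|q_h|^2q_0$ in $\dot b=i\alpha b$. If $q$ is constant, then $U$ is the inclusion of the constants, which gives the last claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:2}]
Let $v$ be $w/N$ restricted to $[N/2,4N]$, and put $\epsilon=N^{\si-1}$. Then $\|v\|_{\ell^2}\les\epsilon$ and $\|\cl v\|_{L^1\ell^2}\les N^{1+}\epsilon^3$. For each $n$ let $q_h=v_{n+h}\mathbf 1_{|h|\le c_*n}$ and $\nu=N^2\mu_n/(6n)=O(1)$. By \eqref{eq:red} and \eqref{eq:V},
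\begin{equation}\label{eq:q}
\begin{split}
\dot q_h={}&i\big(n^3+\psi_n-12n\nu\|q\|_{\ell^2}^2+3n^2h\big)q_h+3in\,(D^2q+2\nu|q|^2q)_h\\
&+N^{-1}R_{n+h}\mathbf 1_{|h|\le c_*n}+O(\epsilon^2|h|)\,q_h+ih^3q_h\\
&+\sum_{xy\ne0}O\big(N^{0+}(|h|+|x|+|y|)\big)\,v_{n+h+x}\overline{v_{n+h+x+y}}\,v_{n+h+y}.
\end{split}
\end{equation}
The last sum vanishes for $|h|>3c_*n$, and it includes the errors caused by the cutoff. Put
\[
\mathbf b=\sum_{d\le11}\nu^{\frac{d-1}2}b_d(q),\qquad A_n=3n\sum_{4\le d\le10}\nu^{\frac d2}\alpha_d(q).
\]
Fixing all but $l$ of the $\xi_j$ prescribes $\sum\pm h_j$ on $d-l$ consecutive groups. So $b_d$ has type $0$, and it has type $l$ after multiplication by $\lan{\xi_{(1)}}\cdots\lan{\xi_{(l)}}$. Likewise $\alpha_d$ has type $2$. In particular $|A_n|\les N^{3/2+}\epsilon^4$. Since $|\phi_n|\les N\epsilon^2$, this bounds $\dot\theta_n$.

We compute the contribution of each term in \eqref{eq:q} to $N\dot{\mathbf b}$. We have $d\mathbf b[iq]=i\mathbf b$ and $d\mathbf b[iDq]=0$. So by Lemma~\ref{le:nls}, the first line gives $i(n^3+\dot\theta_n)N\mathbf b$, up to $N^2$ times forms of type $2$ and degree at least $13$. These are $O(N^{5/2+}\epsilon^{13})$. The term containing $R$ gives $R_n$, up to an error $O(\epsilon^2N^{1/3}N^{4\si-3+})$ in $L^1\ell^2_N$, by Bernstein's inequality. The next term does not affect $b_1$, and gives forms of type $1$ and size $O(N^{1+}\epsilon^5)$. All of these errors are $O(N^{0.15})$.

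The term $ih^3q_h$ multiplies the coefficients of $b_d$ by $i\sum\pm h_j^3$. Now
\[
\sum\pm h_j^3=3\sum\pm\xi_{j-1}\xi_j(\xi_{j-1}+\xi_j),\qquad\Om=3\sum\pm\xi_{j-1}\xi_j(2n+\xi_{j-1}+\xi_j).
\]
Let $|\xi_j|=\xi_{(1)}$ and $\Sigma=\xi_{j-1}+\xi_j+\xi_{j+1}$, so $|\Sigma|\le n$. Up to sign, the terms containing $\xi_j$ add up to $3\xi_j(\xi_{j+1}-\xi_{j-1})$ times $\Sigma$ and $2n+\Sigma$, respectively. Hence
\begin{equation}\label{eq:e1}
\Big|\sum\pm h_j^3\Big|\les\xi_{(1)}|\Om|/N+\xi_{(1)}\xi_{(2)}\xi_{(3)}.
\end{equation}

The last sum in \eqref{eq:q} replaces one factor of $b_d$ by three. This raises the type by two in general. It raises it by only one if $x$ or $y$ is fixed, since two of the new factors then form a separate group. The old resonance function is $O(N\xi_{(1)}\xi_{(2)})$, and the new one, $\Om$, differs from it by a quantity of size $\sim N|xy|$. Therefore
\begin{equation}\label{eq:e2}
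|h|+|x|+|y|\les\xi_{(1)}+\frac{|\Om|/N+\xi_{(1)}\xi_{(2)}}{\min(|x|,|y|)}.
\end{equation}
By \eqref{eq:e1} and \eqref{eq:e2}, the last two terms of \eqref{eq:q} contribute to $\dot{\mathbf b}$ forms of type $1$ multiplied by $\Om/N$, and forms of type $3$. The latter do not occur in degree $3$. By Lemma~\ref{le:type}, the total can be written $C+i(\Om/N)C'$, where $C$ and $C'$ are sums of bounded forms of degrees at least $5$ and $3$, respectively.

Define $z_n=N\mathbf b-C_n'$. By \eqref{eq:ibp}, the remaining errors in (b) are $NC$, $dC'[\cl v]$ and $\dot\theta_nC_n'$. They are $O(N^{1+}\epsilon^5+N^{0.71+}\epsilon^3)$, which proves (b). Part (a) follows because $\|N\mathbf b-w\|_{\ell^2_N}\les N^{1+}\epsilon^3$ and $\|C'\|_{\ell^2_N}\les N^{0+}\epsilon^3$, and because $N\mathbf b=w_n$ when $q$ is constant.

For (c), Lemma~\ref{le:type} and \eqref{eq:ibp} show that the terms of $A_n$ of degree at least $6$ have time integral $O(N^{1+}\epsilon^6)$. So do the quartic terms with $\Om\ne0$, since these have $|\Om|\gtrsim N$. The quartic terms with $\Om=0$ define $Z_n$. Similarly,
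\[
|z_n|^2-|w_n|^2=2N^2\nu\,\mathrm{Re}(\overline{v_n}\,b_3)+O_{\ell^1_N}(N^{2+}\epsilon^6).
\]
The terms with $\Om\ne0$ have time integral $O(N^{2+}\epsilon^6)$ in $\ell^1_N$, and those with $\Om=0$ define $Z_n'$. By the last claim of Lemma~\ref{le:nls}, there is no term $|w_n|^4$. The bounds for differences follow by multilinearity.
\end{proof}

\section{Proof of Theorem~\ref{th:1}}\label{s:th1}

We begin with an a priori bound, valid for $\si$ on either side of $\frac45$. Take $c_*=\frac1{50}$, $N_0$ large and dyadic, and $T\le\min(T_0,N_0^{-18})$. For $n<N_0$ put $z_n=w_n$ and $\theta_n=0$. Let $y_n=e^{-in^3t-i\theta_n}z_n$. By Lemma~\ref{le:str},
\[
\Big\|\sum_{N\le n<2N}c_ne^{i(nx+n^3t+\theta_n)}\Big\|_{L^6}\les N^{0+}\|c\|_{\ell^2}.
\]
Pairing this function with $R$ and using Propositions~\ref{pr:1} and~\ref{pr:2}, we get
\begin{equation}\label{eq:y}
\|y(t)-y(0)\|_{\ell^2_N}\les N^{4\si-3+}\qquad(N\ge N_0).
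\end{equation}
For $N<N_0$ the left side is $O(T^{1/6}N_0^2)=O(N_0^{-1})$. Hence
\[
\|w(t)\|_{H^{-\si}}\le\|w(0)\|_{H^{-\si}}+O(N_0^{-1/3}).
\]
By continuity, every smooth solution with $\|u_0\|_{H^{-\si}}\le\varrho/4$ satisfies the hypothesis of Proposition~\ref{pr:1} on $[0,T]$. Moreover,
\begin{equation}\label{eq:tail}
\|P_Nu(t)\|_{L^2}=\|P_Nu_0\|_{L^2}+O(N^{0.41}).
\end{equation}

Now let $-\frac45<s\le-\frac12$, and choose $\si=\frac45-\eta>-s$ with $\eta>0$. After enlarging $\varrho$, consider two smooth solutions whose data have $H^s$ norm at most $\varrho/4$. Put
\[
\delta_0=\|w(0)-\tilde w(0)\|_{H^{-\si}},\qquad\vartheta_N=\|e^{i\theta}-e^{i\tilde\theta}\|_{L^\infty\ell^\infty_N}\le2.
\]
The difference of the two test functions above is $O(N^{0+}(\vartheta_N+\delta)\|c\|_{\ell^2})$ in $L^6$. Hence
\begin{equation}\label{eq:dy}
\|y-\tilde y\|_{L^\infty\ell^2_N}\les N^\si\delta_0+N^{4\si-3+}(\delta+\vartheta_N),
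\end{equation}
where for $N<N_0$ the last term is replaced by $N_0^{-1}\delta$. Since $|z_n|=|y_n|$ and $5\si-4=-5\eta$, it follows that for every $K$,
\[
K^{-1}\big\||z|^2-|\tilde z|^2\big\|_{L^\infty\ell^1_K}\les K\delta_0+N_0^{-\eta}(\delta+\vartheta_K).
\]
This is the only place where $\si<\frac45$ is used.

We insert this in \eqref{eq:psi}, using Proposition~\ref{pr:2}(c). The differences of $K^{-3}Z$ in $\ell^\infty_K$ and of $K^{-3}Z'$ in $\ell^1_K$ are bounded by $K^{2\si-3}$ times the $\ell^1$ norm of $|w|^2-|\tilde w|^2$ over frequencies $\sim K$. In that bound we may replace $w$ by $z$ at the cost $O(K^{-0.1}\delta)$. By \eqref{eq:V} we obtain
\begin{equation}\label{eq:dth}
\vartheta_N\les N\delta_0+N_0^{-\eta}\Big(\delta+\sum_K\min(K/N,N/K)^3\,\vartheta_K\Big).
\end{equation}
Next, $\|y\|_{\ell^2_N}\les N^{-s}$ by \eqref{eq:tail}. So \eqref{eq:dy} and Proposition~\ref{pr:2}(a) give, for some $c>0$,
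\begin{equation}\label{eq:dd}
\delta\les\delta_0+N_0^{-1/3}\delta+\sum_NN^{-c}\vartheta_N.
\end{equation}

Take a sequence of smooth data converging in $H^s$. Let $\delta^*$ and $\vartheta_N^*$ be the upper limits of $\delta$ and $\vartheta_N$ as both indices tend to infinity, and let $\vartheta^*=\sup_N\vartheta_N^*$. By dominated convergence in \eqref{eq:dth} and \eqref{eq:dd},
\[
\vartheta^*\les N_0^{-\eta}(\delta^*+\vartheta^*),\qquad\delta^*\les N_0^{-1/3}\delta^*+\vartheta^*.
\]
If $N_0$ was chosen large enough, then $\delta^*=0$. So the solutions form a Cauchy sequence in $C([0,T];H^{-\si})$. By \eqref{eq:tail} their tails are uniformly small in $H^s$, so they converge in $C([0,T];H^s)$. This proves Theorem~\ref{th:1}.\qed

\section{Proof of Theorem~\ref{th:2}}\label{s:th2}

\subsection{The five-wave amplitude}
Let $\mathcal S=\{\xi\in\Gamma_5:\Om(\xi)=0\}$. This is the cone over the Clebsch cubic surface, which is smooth and irreducible. For $\xi\in\mathcal S$ with all $\xi_i$ and $\xi_{ij}$ nonzero, put
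\[
\ca(\xi)=\sum_{l=1}^5\xi_lS_l,\qquad S_l=\sum m_Im_J\,m(\xi_I,\xi_J),
\]
where the second sum runs over the three splittings of the indices other than $l$ into pairs $I,J$.

\begin{lemma}\label{le:amp}
The symbol $H_5$ is real. If $N\to\infty$ and $n/N\to\xi$, with $\xi$ as above, then $N^4H_5(n)\to\frac89\ca(\xi)/\prod\xi_i$.
\end{lemma}

\begin{proof}
Reality is clear from the definitions. Near $N\xi$, $E_5$ is supported in $\tau\les N^{-3}$. So $H_5$ is continuous and homogeneous of degree $-4$ there, and it suffices to take $n=N\xi$. Set $\kappa=0$, as (S3) allows, and put $G=ih_3/\Om$. Then $\{H_2,G\}=h_3$ and $\p_\tau G=F_3$. From \eqref{eq:hom} and the Jacobi identity,
\[
E_5+\p_\tau\Big(\tfrac13\{\{h_3,G\},G\}-\{h_4,G\}\Big)=\Big\{H_2,\ \tfrac13\{\{F_3,G\},G\}-\{F_4,G\}\Big\}.
\]
The right side vanishes at $n$. At $\tau=\tau_*$, $G$ vanishes on all the triples involved. Hence $H_5(n)$ equals $\frac13\{\{h_3,G\},G\}$ at $\tau=0$. By \eqref{eq:br} this is
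\[
\frac83\sum_{(I,J)}m_Im_J\,m(n_I,n_J)\,\frac{n_In_J}{\Om_I}\Big(\frac1{\Om_J}+\frac1{\Om_I+\Om_J}\Big),
\]
summed over ordered disjoint pairs. Adding the terms $(I,J)$ and $(J,I)$ gives the factor $3n_In_J/(\Om_I\Om_J)=\frac13\prod_{i\in I\cup J}n_i^{-1}$, and the lemma follows.
\end{proof}

\subsection{Choice of a resonance}
The hypothesis $m\not\equiv1$ enters through the next lemma. For $0<x<1$ put
\[
\ca_0(x)=f(x^2)-1+(x^{-1}-x)V'(\log x),\quad\Delta(x)=(x^3+x^{-3})V''(0)-2V''(\log x).
\]

\begin{lemma}\label{le:rig}
If $\ca_0\Delta\equiv0$ on $(0,1)$, then $m\equiv1$.
\end{lemma}

\begin{proof}
By symmetry it suffices to show that $f=1$ on $[0,1]$. Suppose that $[0,x_0]$, $0\le x_0<1$, is the largest interval on which $f=1$. We claim that for $x\le x_1$, with $x_1$ slightly larger than $x_0$,
\begin{equation}\label{eq:vol}
|V'(\log x)|\les x\sup_{y\le x}|f(y^2)-1|.
\end{equation}
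This is clear wherever $\ca_0(x)=0$. By \eqref{eq:V}, $V(\log x)=0$ for $x\le x_0$. So if $V''(0)\ne0$, then $\Delta\ne0$ on $(0,x_1]$ and the claim follows. If $V''(0)=0$, then $\ca_0$ vanishes on the support of $V''(\log x)$. Off this support, $V'(\log x)$ equals its value at the nearest point of the support to the left, or zero if there is none. The claim follows again.

If $x_0>0$, then \eqref{eq:vol} shows that $V(\log x)=0$ slightly beyond $x_0$. Then \eqref{eq:V} gives $f=1$ there, a contradiction. If $x_0=0$, let $M=\sup_{x\le x_1}|f(x)-1|/x^2<\infty$. By \eqref{eq:vol}, $|V(\log x)|\les Mx^5$. Iterating \eqref{eq:V},
\[
|f(x)^2-1|\le\sum_{k\ge0}\Big|V\Big(\log\frac x{1+kx}\Big)\Big|\les Mx^4.
\]
So $M\les Mx_1^2$. For small $x_1$ this forces $M=0$, again a contradiction.
\end{proof}

Let $\varsigma_i$ be the sign of $\xi_i$, and define
\[
W(y)=\sum_{i,l=1}^5\varsigma_i\varsigma_l\,V\big(y+\log|\xi_i/\xi_l|\big),\qquad W_0=W(0)+\tfrac52(2-m_*).
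\]
The number $W_0$ will measure the effect of a resonance on its own phase. The even function $W$ will measure its effect on a rescaled copy.

\begin{lemma}\label{le:xi}
Let $m\not\equiv1$ and $y_0>0$. There is $\xi\in\mathcal S\cap\mathbb Z^5$ with the following properties.
\begin{itemize}
\item[(i)] $\ca(\xi)\ne0$, $W_0\ne0$, and $W\not\equiv0$ on $(y_0,\infty)$.
\item[(ii)] If $c\in\mathbb Z^5$, $0<\sum|c_i|\le5$ and $c\cdot\xi=0$, then $c=\pm(1,1,1,1,1)$.
\item[(iii)] For all large real $N$ and all $|Y|\le N^{0.61}$, there is $n\in\Gamma_5\cap\mathbb Z^5$ with $n=N\xi+O(N^{0.6})$ and $\Om(n)=Y+O(N^{0.57})$.
\end{itemize}
\end{lemma}

\begin{proof}
We first find a real point satisfying (i). By Lemma~\ref{le:rig}, fix $x$ with $\ca_0(x)\Delta(x)\ne0$. Consider
\begin{equation}\label{eq:fam}
\xi=\big(a+\tfrac{p_1}2,\,-a+\tfrac{p_1}2,\,b+\tfrac{p_2}2,\,-b+\tfrac{p_2}2,\,p\big),\qquad p=-p_1-p_2.
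\end{equation}
This lies on $\mathcal S$ when $4p_1a^2+4p_2b^2=(p_1+p_2)(p_1^2+3p_1p_2+p_2^2)$. Take $p_1=-x^2$, $p_2=1$ and $a\to\infty$, with $b=xa+O(1/a)$. Since $f'(0)=0$, a factor $m$ with exactly one bounded argument equals $1+O(a^{-2})$. The other factors occur in pairs at nearby points, and expanding about the midpoints gives
\begin{align*}
S_{1},S_2&=1+m(a,b\pm\tfrac p2)^2+m(a,-b\pm\tfrac p2)^2+O(a^{-2}),\\
S_5&=f(x^2)+m(a,b)^2+m(a,-b)^2+O(a^{-1}).
\end{align*}
The formula for $S_3,S_4$ is that for $S_1,S_2$ with $a$ and $b$ exchanged. Therefore $a(S_1-S_2)\to px^{-1}V'(\log x)$ and $b(S_3-S_4)\to-pxV'(\log x)$. It follows that $\ca(\xi)\to p\,\ca_0(x)\ne0$.

Next, for a function $\varphi$ with bounded derivatives,
\[
\sum_{i\le4}\varsigma_i\varphi(\log|\xi_i|)=\frac1a\big(x^{-1}\varphi'(\log xa)-x^2\varphi'(\log a)\big)+O(a^{-3}).
\]
Applying this twice, and using \eqref{eq:V} and $V(0)=m_*-1$, we find
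\[
W_0=4-\tfrac32m_*-a^{-2}x\Delta(x)+O(a^{-3}).
\]
Whatever the value of $m_*$, this is nonzero for large $a$. Applying it once, we find
\[
aW\big(y+\log(a/|p|)\big)\to x^{-1}V'(y-\log x)-x^2V'(y).
\]
Since $\Delta(x)\ne0$ we have $0<\sup|V'|<\infty$, so this limit is not identically zero. Thus (i) holds for large $a$.

Condition (i) is open, and (ii) excludes only finitely many hyperplane sections. Rational points of $\mathcal S$ are dense near our point. Indeed, for generic rational $p_1,p_2$, the equation following \eqref{eq:fam} is a nondegenerate conic with the rational point $(a,b)=(\frac{p_1}2,-p_1-\frac{p_2}2)$.

For (iii), recall that a generic plane section of a smooth cubic surface is a smooth cubic curve. At all but finitely many points of such a curve (the flexes and the sextactic points), the osculating conic is smooth and has contact of order exactly five. So the pairs of a point and a plane through it for which this fails lie in a proper subvariety. We may therefore choose a rational pair outside it, with the point $\xi$ satisfying (i) and (ii). The osculating conic is unique, hence defined over $\mathbb Q$. Parametrize it with $\xi$ at $k=\infty$ and clear denominators. We obtain $\xi,\xi',\xi''\in\Gamma_5\cap\mathbb Z^5$ such that
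\[
\Om(\xi k^2+\xi'k+\xi'')=ck+c',\qquad c\ne0.
\]
Take $n=l(\xi k^2+\xi'k+\xi'')$, with integers $1\le l\les N^{0.044}$ and $k=\pm\lfloor\sqrt{N/l}\rfloor$. Then $n=N\xi+O(N^{0.6})$ and $\Om(n)=\pm cl^{5/2}N^{1/2}+O(l^3)$. These values span $[-N^{0.61},N^{0.61}]$ with gaps $O(N^{0.57})$.
\end{proof}

\subsection{The initial data}
Choose $\si=\frac45+\eta\le-s$ with $\eta>0$. It suffices to construct small data converging in $H^{-\si}$. We work in the unit ball, and shrink $T$ so that the a priori bound of Section~\ref{s:th1} applies. Fix $\xi$ from Lemma~\ref{le:xi}, with $e^{y_0}=10^{1/\eta}$.

We claim that there is a transcendental $\La\ge e^{y_0}$ for which $\ve=|W(\log\La)|$ is positive and as small as we please, and
\begin{equation}\label{eq:La}
\ve\le\La^{-2},\qquad|W(k\log\La)|\le\ve^{0.9k}\quad(k\ge1).
\end{equation}
Indeed, take $y_1\ge y_0$ below and close to the upper end, finite or infinite, of the support of $W$. Then $e^{2y}|W(y)|$ is small on $(y_1,\infty)$, by continuity or by \eqref{eq:V}. Choose $\log\La>y_1$ at which $y^{-1}\log(1/|W(y)|)$ is less than $\frac{10}9$ times its infimum over $(y_1,\infty)$. This is an open condition, and it implies \eqref{eq:La}.

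Put $\La_j=\La^j$ and $\rho_j=\La_j^{3/5}10^{4j/5}\le\La_j^{3/5+\eta}$. Let $j_0$ be large, depending on all previous choices, and let $J>j_0$. All bounds below are uniform in $J$, and $j,k$ range over $[j_0,J]$. Using Lemma~\ref{le:xi}(iii), choose $n^j=\La_j\xi+O(\La_j^{0.6})$ with $\Om(n^j)=Y_j+O(\La_j^{0.57})$, where
\[
Y_j=\frac43\sum_k\rho_k\sum_{i,l}\varsigma_iV\Big(\log\frac{\La_j|\xi_i|}{\La_k|\xi_l|}\Big)+\frac23(2-m_*)\rho_j\sum_i\varsigma_i=O(\rho_j).
\]
Let $S=\{\pm n_i^j\}$.

Consider sums $\sum a_j\La_j$ with between one and five terms and bounded nonzero integer coefficients. Each such sum is $\gtrsim$ its largest $\La_j$; otherwise a limiting argument would produce an integer polynomial vanishing at $\La$. With Lemma~\ref{le:xi}(ii), this has two consequences. First, the only quintuples in $S$ with zero sum are the permutations of $\pm n^j$. Second, the numbers $|n_i^j|$ have ratios bounded away from $1$. We fix $c_*$ so that each window $|k-n|\le c_*n$ with $n\in S$, $n>0$, contains no other element of $S$. Estimate \eqref{eq:y} holds for this $c_*$ as well.

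We take $w(0)$ supported on $S$, with
\[
|w_n(0)|^2=|n|(\rho_j+\varsigma_i\iota_j)\qquad\text{for }n=n_i^j.
\]
The numbers $\iota_j$ are chosen so that, at time zero,
\begin{equation}\label{eq:tune}
\Om(n^j)+\sum_i\varsigma_i\phi_{|n_i^j|}=0\qquad\text{for all }j.
\end{equation}
To see that this is possible, note that by \eqref{eq:psi} and the choice of $Y_j$, the left side equals $O(\La_j^{0.57})+\sum_kM_{jk}\iota_k$, where
\[
M_{jj}=-\tfrac43W_0+o(1),\qquad M_{jk}=-\tfrac43W\big((j-k)\log\La\big)+o(1)\La^{-3|j-k|}\quad(k\ne j).
\]
Here $o(1)$ refers to $j_0\to\infty$. By \eqref{eq:La}, $\sum_{k\ne j}\La^{|j-k|}|M_{jk}|$ is small. So a Neumann series solves \eqref{eq:tune} with $\iota_j=O(\La_j^{0.57})=o(\rho_j)$.

The level $j$ contributes $O(\La_j^{-\eta})$ to $\|w(0)\|_{H^{-\si}}^2$, so the data are small. By Lemma~\ref{le:amp},
\[
G_j:=2H_5(n^j)\prod_i|w_{n_i^j}(0)|=(G+o(1))\,100^j,\qquad G\ne0.
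\]
Let $\Theta_*=0$ if $W_0G<0$, and $\Theta_*=\pi$ otherwise. We make the coefficients $w_{n_i^j}(0)$ positive for $i\ge2$. We give $w_{n_1^j}(0)$ the argument $\Theta_*+x_j^0$, where
\[
x_j^0=0\quad(j<J),\qquad x_J^0=\pm\ve.
\]
Inverting the normal form gives smooth solutions $u^{\pm,J}$. For fixed $j$, both $n^j$ and $\iota_j$ are bounded in $J$. So along a subsequence each $n^j$ is eventually constant, and $u^{+,J}(0)$ and $u^{-,J}(0)$ converge in $H^{-\si}$ to the same small $u_0$.

\subsection{The chain of pendulums}
Put $z_{-n}=\overline{z_n}$. By \eqref{eq:y} and Proposition~\ref{pr:2}(a),
\begin{equation}\label{eq:off}
\|P_K(w-z\mathbf 1_S)\|_{L^\infty L^2}\les K^{0.41}.
\end{equation}
For positive $n\in S$, the same estimates give
\[
z_n=w_n(0)\,e^{in^3t+i\theta_n}\big(1+O(n^{-1/2})\big).
\]
So we may define $\Theta_j(t)=\arg\prod_iz_{n_i^j}(t)$ continuously in $t$.

By Bernstein's inequality, the function in \eqref{eq:off} is $O(K^{\si-0.055})$ in $L^6$. By the remark after \eqref{eq:five} and Proposition~\ref{pr:1}, we may therefore replace $R_n$ by $X_{H_5}(z\mathbf 1_S)_n$, with an error $O(|n|^{0.15})$ in $L^1_t$. For $n=n_i^j$ only the quintuple $n^j$ contributes. So Proposition~\ref{pr:2}(a) and (b) give
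\[
\frac{|z_n(t)|^2-|w_n(0)|^2}{|n|}=\varsigma_iG_j\int_0^t\sin\Theta_j+O(\La_j^{-0.04}).
\]
Next we compute $\theta_n$ for positive $n\in S$. The windows about points of $S$ contain no other point of $S$, so \eqref{eq:off} makes the terms $Z$ and $Z'$ in Proposition~\ref{pr:2}(c) negligible at these points. Also, the frequencies of size $K$ outside $S$ contribute $O(K^{-0.18})$ to $\sum|w_k|^2/k$. Hence, up to $O(n^{-0.1})$, $\theta_n$ is the integral of $\phi_n$ evaluated at $z\mathbf 1_S$. With \eqref{eq:tune} we conclude that
\begin{equation}\label{eq:Th}
\Theta_j(t)=\Theta_*+x_j^0+\sum_kM_{jk}G_k\int_0^t(t-t')\sin\Theta_k(t')\,dt'+O(\La_j^{-0.04}).
\end{equation}

Let $\lambda_j=|M_{jj}G_j|^{1/2}$, so that $\lambda_{j+1}/\lambda_j=10+o(1)$. Write the right side of \eqref{eq:Th}, without the error, as $\Theta_*+x_j(\lambda_jt)$. For $j_0$ large,
\begin{equation}\label{eq:pend}
x_j''=\sin x_j+f_j,\qquad f_j(r)=\sum_{k\ne j}c_{jk}\sin x_k(\lambda_kr/\lambda_j)+O(\ve^2),
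\end{equation}
with $x_j(0)=x_j^0$, $x_j'(0)=0$ and $c_{jk}=M_{jk}G_k/(M_{jj}G_j)$. By \eqref{eq:La},
\[
|c_{j,j\pm1}|\sim\ve,\qquad\sum_{|k-j|\ge2}|c_{jk}|\les\ve^{1.8},
\]
and the sign $\varsigma$ of $c_{j,j+1}$ does not depend on $j$ or $J$. In these bounds and in the next lemma, constants depend only on $m$ and $\xi$. Put $\ell=\log(1/\ve)$. We take $j_0$ so large that $2\ell/\lambda_{j_0}\le T$ and $|\lambda_{j+1}/\lambda_j-10|\le\ve$.

\begin{lemma}\label{le:fall}
If $\ve$ is small, each $|x_j|$ first reaches $1$ at a time $r_j\le2\ell$, and $x_j(r_j)=\beta_j:=\pm\varsigma^{J-j}$. Moreover,
\begin{equation}\label{eq:max}
-C\ve\le\beta_jx_j(r)\le e^{(r-r_j)/2}+C\ve\qquad(0\le r\le r_j).
\end{equation}
\end{lemma}

\begin{proof}
Since $|f_j|\les\ve$, and $\sin x/x\ge\frac12$ for $|x|\le1$, \eqref{eq:max} follows from the first claim by the maximum principle. Also $|x_j(r)|\les\ve e^r$ for every $j$. Hence, with $\lambda=\lambda_{j+1}/\lambda_j$,
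\[
f_j(r)=c_{j,j+1}\sin x_{j+1}(\lambda r)+O(\ve^{1.8}e^{r/9}),
\]
where the first term is absent if $j=J$. We use downward induction on $j$, and first show that
\begin{equation}\label{eq:kick}
K_j:=x_j^0+\int_0^{\ell/2}e^{-r}f_j(r)\,dr\qquad\text{satisfies}\qquad\beta_jK_j\gtrsim\ve^{11/9}.
\end{equation}
This is clear for $j=J$. For $j<J$, put $r_*=r_{j+1}\in[\ell-C,2\ell]$ and $X(r)=\beta_{j+1}x_{j+1}(r_*+r)$. The energy $\frac12X'^2+\cos X-1$ is $O(\ve\ell)$ at $r=0$. So as $\ve\to0$, $X$ converges locally uniformly, and uniformly in $j$ and $J$, to the increasing separatrix $X_0$ with $X_0(0)=1$. By \eqref{eq:max}, dominated convergence, and the fact that $\ve e^{r_*/\lambda}\to0$,
\[
\int_{-r_*}^{\lambda\ell/2-r_*}e^{-r/\lambda}\sin X\,dr\longrightarrow\int_{\mathbb R}e^{-r/10}X_0''\,dr=\frac1{10}\int_{\mathbb R}e^{-r/10}X_0'\,dr>0.
\]
Hence $\beta_jK_j\ge c\,\ve e^{-r_*/\lambda}-C\ve^{1.8}$, which gives \eqref{eq:kick}.

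On $[0,\ell/2]$ we have $|\sin x_j-x_j|\les\ve^3e^{3r}$. Integrating the equations for $x_j\pm x_j'$, we find at $r=\ell/2$ that
\[
x_j+x_j'=\ve^{-1/2}\big(K_j+O(\ve^2)\big),\qquad x_j-x_j'=O(\ve).
\]
So $\beta_jx_j$ and $\beta_jx_j'$ are both at least $\ve^{3/4}$ at that time. From then on, $\beta_jx_j''\ge\frac14\beta_jx_j$ until $\beta_jx_j$ reaches $1$. This takes a time at most $\frac32\ell$.
\end{proof}

We apply Lemma~\ref{le:fall} at the level $j_0$. For the two choices of sign, $x_{j_0}$ leaves $(-1,1)$ through opposite ends. By \eqref{eq:max}, at the earlier of the two exit times the two values differ by an amount in $[0.9,2]$. These functions are Lipschitz uniformly in $J$. So after passing to a further subsequence, there is one time $t\in(0,T]$ at which the two values of $\Theta_{j_0}$ differ by an amount in $[\frac12,3]$, for every $J$.

Finally, for $n=n_i^{j_0}$ we have $|z_n|\ge1$, and $u_n=(1+o(1))z_n$ by Lemma~\ref{le:nf} and Proposition~\ref{pr:2}(a). So for one of these five frequencies, and along a last subsequence, $|u_n^{+,J}(t)-u_n^{-,J}(t)|$ stays bounded away from zero. This proves Theorem~\ref{th:2}.\qed

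\end{document}
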